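\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\GG{\mathbb G}
\newcommand\G{\boldsymbol G}
\newcommand\E{\mathbb E}
\newcommand\bE{\bar{\mathbb E}}
\newcommand\pr{\mathbb P}
\newcommand\NN{\mathbb N}
\newcommand\ZZ{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\eul{\mathrm e}
\newcommand\one{\mathbf 1}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cX{\mathcal X}
\newcommand\cZ{\mathcal Z}
\newcommand\So{\Sigma^\circ}
\newcommand\KL{D_{\mathrm{KL}}}
\newcommand\whp{w.h.p.}
\DeclareMathOperator{\dist}{dist}
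\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title{The exact chromatic number of random regular graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the chromatic number of the random $d$-regular graph for every sufficiently large fixed $d$.
It equals the lower bound of Ayre, Coja-Oghlan and Greenhill, as predicted by the cavity method of statistical physics.
Moreover, for large $q$ and every $d\geq3$ the same algebraic formula gives the exact exponential rate of the probability of being $q$-colourable.
The proof combines a cavity analysis of the fractional moments of the number of clusters of colourings with an absorption argument.
A divisibility argument shows that no integer degree lies exactly on the threshold.
\hfill{\em MSC: 05C80, 05C15}
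\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}
Let $\GG(n,d)$ be a uniformly random $d$-regular graph on $n$ vertices, where $d\geq3$ is fixed and $dn$ is even.
Its chromatic number has been located with increasing precision by the first and second moment methods.
Achlioptas and Moore~\cite{AMoore} confined it to three explicit values.
Kemkes, P\'erez-Gim\'enez and Wormald~\cite{KPGW} reduced these to two, and to one for about half of all degrees.
Coja-Oghlan, Efthymiou and Hetterich~\cite{CEH} proved that \whp
\begin{equation}\label{eqCEH}
\chi(\GG(n,d))\begin{cases}\leq q&\text{if }d\leq(2q-1)\log q-2\log2-o_q(1),\\
>q&\text{if }d\geq(2q-1)\log q-1+o_q(1).\end{cases}
\end{equation}
This settles a set of degrees of density one.
But for infinitely many $q$ there is an integer between the two bounds.

There is a structural reason for the gap.
The first bound in \eqref{eqCEH} matches the predicted condensation transition, beyond which a few clusters contain most colourings and the number of colourings is typically far below its mean.
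Physicists describe this phase by the one-step replica symmetry breaking (`1RSB') cavity method~\cite{KPW,MPWZ,ZK}.
Their prediction involves the functions
\begin{equation}\label{eqSigma}
z_d(\alpha)=\sum_{i=1}^q(-1)^{i-1}\binom qi\Big(1-\frac{i(1-\alpha)}q\Big)^d,\qquad
\Sigma_{d,q}(\alpha)=\log z_d(\alpha)-\frac d2\log\Big(1-\frac{(1-\alpha)^2}q\Big).
\end{equation}
Put
\[
\Sigma_{d,q}=\min_{0\leq\alpha\leq1}\Sigma_{d,q}(\alpha)\leq\Sigma_{d,q}(1)=0,\qquad d_q=\min\{d\geq3:\Sigma_{d,q}<0\}.
\]
Zdeborov\'a and Krzakala~\cite{ZK} predicted that $q$-colourability is lost exactly at degree $d_q$.
Ayre, Coja-Oghlan and Greenhill~\cite[Theorem~1.1]{ACG} established one half of this by interpolation:
\begin{equation}\label{eqACG}
\chi(\GG(n,d))>q\quad\text{\whp}\qquad\text{if $q\geq3$ and $d\geq d_q$.}
\end{equation}
The other half asks for colourings inside the condensed phase.
We prove it for all large $q$.

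\subsection{The chromatic number}
The main result reads as follows.

\begin{theorem}\label{Thm_main}
There is $q_0$ such that for all $q\geq q_0$ and $3\leq d<d_q$ we have $\chi(\GG(n,d))\leq q$ \whp
\end{theorem}

Each $d_q$ is finite, because $z_d(0)\leq q(1-1/q)^d$.
Hence, Theorem~\ref{Thm_main} and \eqref{eqACG} determine the chromatic number for all large degrees, without exception.

\begin{corollary}\label{Cor_main}
There is $d_0$ such that for every $d\geq d_0$ we have $\chi(\GG(n,d))=\min\{q\geq3:d<d_q\}$ \whp
\end{corollary}

In particular, $\chi(\GG(n,d))$ is concentrated on a single value that does not depend on $n$.
We do not compute $q_0$, and our proof does not settle the prediction for small $q$.

\subsection{The probability of being colourable}
Theorem~\ref{Thm_main} only involves the sign of $\Sigma_{d,q}$.
The second result identifies its value, for all degrees.

\begin{theorem}\label{Thm_LD}
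There is $q_0$ such that for all $q\geq q_0$ and all $d\geq3$,
\[
\lim_{n\to\infty}\frac1n\log\pr[\chi(\GG(n,d))\leq q]=\Sigma_{d,q}.
\]
\end{theorem}

Thus, for large $d$ we obtain the exponential rate of the lower tail of the chromatic number all the way down to the absolute constant $q_0$.
That a negative 1RSB complexity should be such a rate was proposed, non-rigorously, by Rivoire~\cite{Rivoire}.

\subsection{Related work}
Ding, Sly and Sun confirmed 1RSB threshold predictions for regular NAE-SAT~\cite{DSS1}, for independent sets in random regular graphs~\cite{DSS2} and for $k$-SAT~\cite{DSS3}, in each case for large parameters.
They apply the second moment method to an explicit encoding of the clusters.
We count clusters too, but we do not encode them.
Instead we use the cavity scheme of Aizenman, Sims and Starr~\cite{ASS}, in a form close to the invariance equations of Panchenko~\cite{Pan13} and of Coja-Oghlan and Perkins~\cite{COP}.
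The contraction argument in Section~\ref{Sec_contr} is in the spirit of Talagrand's high temperature analysis~\cite{Tal}, and the quantities that it controls correspond to the two stability conditions of~\cite{KPW}.
The overlap estimate in Section~\ref{Sec_first} is a variant of those of Achlioptas and Naor~\cite{AN} and of Coja-Oghlan and Vilenchik~\cite{CV}.
Rigid colourings are due to Achlioptas and Molloy~\cite{AMolloy}.

For models with Poisson degrees there has been much recent progress.
Panchenko~\cite{PanPotts} proved the M\'ezard--Parisi formula, an infimum over arbitrarily many levels of symmetry breaking, for the Potts antiferromagnet on the binomial random graph.
Carenini~\cite{Car} proved that the $k$-SAT threshold exists for every $k$, using a criterion of Abbe and Montanari~\cite{AbMo}; see also~\cite{OAI,PanSAT,Zak}.
Section~\ref{Sec_conc} borrows from these works the idea of measuring the effect of one variable by the time for which a solution set survives random clauses.

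In Poisson models one can pass from approximate to exact solutions by lowering the density slightly, and the critical density is a single point of a continuum.
An integer degree allows neither step.
We replace the first by an absorption argument (Section~\ref{Sec_absorb}) and deal with the second by arithmetic (Lemma~\ref{Lem_tie}).

\subsection{Preliminaries and notation}
A colouring is a proper $q$-colouring, and $q$ is assumed to be large.
Let
\[
\ell=\log q,\quad\zeta=\ell^{-1/4},\quad d_\pm=(2q-1)\ell\pm4,\quad
f=\ell+\frac d2\log(1-1/q),\quad g=\frac q2(1-1/q)^d.
\]
Unless stated otherwise $d\geq d_-$, so that $g\leq1/q$.
The symbols $O_q,o_q$ refer to $q\to\infty$ and are uniform in all other parameters, while $O,o$ and `\whp' refer to $n\to\infty$.
The letter $C$ denotes numbers that depend on $q$ and $d$ only.
We write $H$ for entropy, $\KL$ for relative entropy, and $\|\cdot\|$ for the Euclidean norm of a vector or a matrix.

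Suppose that $X_1,\dots,X_D\in[q]\cup\{*\}$ are independent and let $A=[q]\setminus\{X_1,\dots,X_D\}$.
The events $\{c\in A\}$ are pairwise non-positively correlated.
Hence, for $Q\subset[q]$ and $s=\E|A\cap Q|$,
\begin{equation}\label{eqmissing}
\frac s{1+s}\leq\pr[A\cap Q\neq\emptyset]\leq s,\qquad\pr[|A\cap Q|\geq2]\leq s^2/2.
\end{equation}
We call $X_j$ {\em symmetric with parameter $\alpha$} if it equals $*$ with probability $\alpha$ and is a uniformly random colour otherwise.
If all $X_j$ are of this kind then $\pr[A\neq\emptyset]=z_D(\alpha)$.
For $D=d-1$ we then let $\Phi(\alpha)=\pr[|A|\geq2\mid A\neq\emptyset]$.

\section{Outline}\label{Sec_outline}

In this section we state the main intermediate results and derive the theorems from them.

\subsection{The complexity}
The following facts about \eqref{eqSigma} are proved in Section~\ref{Sec_asym}.

\begin{proposition}\label{Prop_asym}
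On $[0,1/10]$ we have $\Phi'\leq1/2$, and $\Phi$ has a unique fixed point $\alpha^*$ there.
It satisfies $0<\alpha^*\leq3g$ and $\Sigma_{d,q}'(\alpha^*)=0$.
The number $\So=\Sigma_{d,q}(\alpha^*)$ satisfies
\[
\So=f-g+O_q(\ell/q^2),\qquad\Sigma_{d,q}=\min\{0,\So\}.
\]
\end{proposition}

We call $\So$ the {\em complexity}.
By the proposition it is strictly decreasing in the integer $d$, and
\begin{equation}\label{eqwindow}
g=\frac1{2q}+O_q(q^{-2}),\qquad\So=\frac{(2q-1)\ell-1-d}{2q}+O_q(\ell/q^2)\qquad\text{if }d\leq d_+.
\end{equation}
Our probabilistic arguments need $\So\neq0$, which no asymptotic expansion can guarantee.

\begin{lemma}\label{Lem_tie}
We have $\So\neq0$.
\end{lemma}
\begin{proof}
The sum $\sum_{i=0}^q(-1)^i\binom qii^j$ is $(-1)^qq!$ times a Stirling number, which vanishes for $j<q$.
So
\[
R_d(X)=\frac1{q!}\sum_{i=0}^q(-1)^i\binom qi(X-i)^d
\]
lies in $\ZZ[X]$ and has degree $d-q$.
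Also $R_d'=dR_{d-1}$.
With $X=q/(1-\alpha)$ and $Q=X^d-q!R_d(X)$ we have $\Sigma_{d,q}(\alpha)=\log Q-\frac d2\log(X^2-q)$.
Now take $\alpha=\alpha^*$.
The stationarity condition $(X^2-q)Q'=dXQ$ becomes
\[
X^{d-1}=(q-1)!\,\big(XR_d(X)-(X^2-q)R_{d-1}(X)\big).
\]
The right side has degree less than $d-1$, so $X$ is an algebraic integer.
Let $\mathfrak p$ be a prime ideal of the ring of integers of $\mathbb Q(X)$ that contains $q-1$.
Then $X\in\mathfrak p$, and hence $Q\in\mathfrak p$.
If $\So=0$ then $Q^2=(X^2-q)^d$, whence $q\in\mathfrak p$.
This is impossible.
\end{proof}

\subsection{Clusters}
Give each of $n$ vertices $d$ slots, order the $dn$ slots uniformly at random, and pair up the first $2m$ slots consecutively.
This defines a multigraph $\G(n,m)$.
The remaining slots, in their random order, are the {\em cavities}.
If $2m=dn$ then $\G(n,m)$ is simple with probability bounded away from zero, and given that it is simple it is distributed as $\GG(n,d)$~\cite[Chapter~9]{JLR}.
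Mostly we work with
\[
2m=(1-\theta)dn,\qquad0<\theta<\theta_0,
\]
where $\theta_0$ is sufficiently small in terms of $q$ and $d$.

For $\sigma,\tau:[n]\to[q]$ let
\[
\imb(\sigma)=\sum_{a\in[q]}\Big(\frac qn|\sigma^{-1}(a)|-1\Big)^2,\qquad
\dist(\sigma,\tau)=\frac qn\max_{a\in[q]}|\sigma^{-1}(a)\triangle\tau^{-1}(a)|.
\]
Their {\em overlap} is the matrix with entries $|\sigma^{-1}(a)\cap\tau^{-1}(b)|/n$.
Link two colourings if their distance is at most $1/20$.
The resulting components are the {\em clusters}, and $N$ denotes their number.
The {\em list} of a vertex $v$ in a cluster $\cC$ is $\{\sigma_v:\sigma\in\cC\}$, and $v$ is {\em frozen} if its list has one element.

A {\em shift} of a colouring $\sigma$ is a vertex set $U$ together with a {\em target} colour $c_v\neq\sigma_v$ for each $v\in U$.
A {\em defect} of the shift is an edge $vw$ with $v\in U$, $w\notin U$ and $\sigma_w=c_v$.
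Any map $\tau:[n]\to[q]$ defines a shift on $\{v:\tau_v\neq\sigma_v\}$, and all of its defects are monochromatic under $\tau$.
Taking a union of shifts creates no new defects, whichever of its targets a vertex keeps.

\begin{definition}
A colouring $\sigma$ is {\em tame} if $\imb(\sigma)\leq\zeta^2$ and the following holds for every shift with at most $5\zeta n/q$ defects and at most $n/(5q)$ vertices in each colour class.
The shift has fewer than $\zeta n/q$ vertices in each class, fewer than $\zeta n/q$ vertices with any given target, and fewer than $\ell n/q$ vertices in total.
A cluster is tame if all its members are.
\end{definition}

Let $\sigma$ be tame.
Then every colouring within distance $1/10$ of $\sigma$ is within distance $2\zeta$, and these colourings form the cluster of $\sigma$.
By uniting their shifts one at a time we see that
\begin{equation}\label{eqlists}
\text{fewer than $\ell n/q$ vertices are unfrozen, and each colour is in the list of fewer than $2\zeta n/q$ of them.}
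\end{equation}

A colouring $\sigma$ is {\em rigid} if every vertex $v$ has a neighbour of each colour $b<\sigma_v$.
Every cluster contains a rigid colouring, namely a minimiser of $\sum_v\sigma_v$.
A cluster is {\em good} if it is tame and contains a rigid $\sigma$ with $\imb(\sigma)\leq q^{-1/10}$.
Two good clusters are {\em equivalent} if they differ by a permutation of the colours.
They are {\em orthogonal} if they contain colourings whose overlap has all entries at most $\zeta/q$ and trace at most $q^{-1/2}$.
Section~\ref{Sec_first} proves the following.

\begin{proposition}\label{Prop_first}
The following bounds hold in $\G(n,m)$, up to factors $\eul^{o(n)}$.
\begin{enumerate}[(i)]
\item The expected number of colourings that are not tame is at most $\eul^{n(f-\ell^{1/3}/q)}$, while $\E N\geq\eul^{n(f-O_q(1/q))}$.
\item The expected number of clusters that are not good is at most $\eul^{n(\So-q^{-1.1})}$.
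\item If $d\leq d_+$, the expected number of pairs of good clusters that are neither equivalent nor orthogonal is at most $\eul^{n(2\So-1/(20q))}$.
\item If $d>d_+$, the expected number of inequivalent pairs of good clusters is at most $\eul^{n(\So-1/q)}$.
\end{enumerate}
\end{proposition}

We will also use the following {\em insertion} of an edge.
Take the first two cavities $a,a'$ and a uniformly random oriented edge $(v,v')$, and replace this edge by $av$ and $a'v'$.
By symmetry this turns $\G(n,m)$ into $\G(n,m+1)$.
A colouring with $\imb(\sigma)\leq\zeta^2$ stays proper with probability at least $1-3/q$.

\subsection{Fractional moments}
We study $\E[N^x]$ as $x$ varies.
To prepare for the absorption argument we add a perturbation.
Let $\eps\geq0$ be sufficiently small in terms of $q$ and $d$, and let $\gamma=\eps^{50}$.
A {\em literal} is a pair $(v,Q)$ of a vertex and a set of $14$ colours; it stands for the requirement $\sigma_v\notin Q$.
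Select each literal independently with probability $\eps$, and let $B_v$ be the union of the sets selected at $v$.
A {\em state} is a pair $(\cC,I)$ of a cluster and a set $I\subset\{v:B_v\neq\emptyset\}$ of {\em exempt} vertices such that
\[
\cC_I=\{\sigma\in\cC:\sigma_v\notin B_v\text{ for all }v\notin I\}\neq\emptyset.
\]
Its weight is $\gamma^{|I|}$.
Let $Z$ be the total weight of all states, and let $\langle\cdot\rangle$ denote the average over independent states drawn in proportion to their weights.
The states over one cluster weigh at most $\eul^{\gamma n}$ in total, and $Z=N$ if $\eps=0$.
Put
\[
F(n,m)=\E[Z^x].
\]
The {\em tilted law} of the graph and the literals has density $Z^x/F(n,m)$.
We use three regimes:
\begin{enumerate}[(I)]
\item $x=1$ and $\eps=0$;
\item $0<x<1$ and $\So>0$, so that $d\leq d_+$;
\item $x=1+q^{-2}$, $\eps=0$, $\So<0$ and $d\leq d_+$.
\end{enumerate}
Let $F_n^-=\exp(\min\{1,x\}\,n(f-\ell^{1/4}/q))$; this term will absorb the colourings that are not tame.
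Let $\Gamma$ be the cone of all $(s,t)$ with $s>0$ and $\theta=1-2t/(ds)\in(0,\theta_0)$.

\begin{proposition}\label{Prop_Lip}
Every sequence $L\to\infty$ has a subsequence along which
$L^{-1}\log(F(\lfloor sL\rfloor,\lfloor tL\rfloor)+F^-_{\lfloor sL\rfloor})$
converges locally uniformly on $\Gamma$.
The limit $u(s,t)$ is locally Lipschitz and $|u(s,t)|\leq Cs$.
\end{proposition}

We call $u$ a {\em scaling limit}.
By passing to a further subsequence we may assume that there is also a scaling limit $u_1$ for regime (I).
We call $(s,t)\in\Gamma$ {\em admissible}
\begin{itemize}
\item always in regime (I);
\item if $u(s,t)>xs\underline\Sigma$ in regime (II), where $\underline\Sigma=\max\{\So/2,\So-q^{-2}\}$;
\item if $u(s,t)>u_1(s,t)$ in regime (III).
\end{itemize}
The next proposition is the core of the paper.
Its proof takes up Sections~\ref{Sec_cavity} and~\ref{Sec_contr}.

\begin{proposition}\label{Prop_cavity}
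Suppose that $u$ is differentiable at an admissible point $(s,t)$.
\begin{enumerate}[(i)]
\item If $\eps=0$ then $|\partial_su+(t/s)\partial_tu-x\So|\leq Cx\theta$ at this point.
\item In regime (II), along a subsequence there are $n\sim sL$ and $m\sim tL$ such that the mean of $\langle|I|\rangle$ under the tilted law is at most $(C\eps^{50}+o(1))n$.
\end{enumerate}
\end{proposition}

Part (i) gives the derivative of $u$ along the rays of $\Gamma$.
By the theorems of Rademacher and Fubini we can integrate it along almost every ray, and the resulting bounds extend to all rays by continuity.

\begin{corollary}\label{Cor_moments}
Fix $\theta\in(0,\theta_0)$.
Then $|n^{-1}\log\E N-\So|\leq C\theta+o(1)$.
If $\So<0$ then $\pr[N>0]\geq\eul^{-o(n)}\E N$.
In regime (II) all points of $\Gamma$ are admissible.
\end{corollary}
\begin{proof}
Integration in regime (I) gives $|u_1-s\So|\leq Cs\theta$.
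This is the first claim.

Suppose that $\So<0$.
If $d>d_+$ then by Proposition~\ref{Prop_first}(ii) and (iv) the number of good clusters has mean $(1-o(1))\E N$ and second moment at most $(q!+o(1))\E N$.
So Cauchy--Schwarz applies.
If $d\leq d_+$, consider regime (III).
The function $u-u_1$ is non-negative and tends to zero at the apex of $\Gamma$.
Almost everywhere on the set where it is positive, its derivative along the rays is at most $q^{-2}\So+C\theta<0$.
Thus $u=u_1$ for every scaling limit, that is, $\E[N^x]\leq\eul^{o(n)}\E N$.
H\"older's inequality $(\E N)^x\leq\E[N^x]\,\pr[N>0]^{x-1}$ yields the second claim.

Finally suppose that $\So>0$ and, at first, that $\eps=0$.
Let $\Sigma'=\So-C\theta_0>\underline\Sigma$.
Assume that all scaling limits with exponent $x$ are at least $xs\Sigma'$, as is the case for $x=1$.
Since $N\leq q^n$, the scaling limits with exponent $x'<x$ are at least $s(x\Sigma'-(x-x')\ell)$.
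So all points are admissible if $(1-c)x\leq x'<x$, where $c>0$ does not depend on $x$.
Integration improves the bound to $x's\Sigma'$.
By iterating we reach every $x\in(0,1)$.
For $\eps>0$ we can exempt all vertices with $B_v\neq\emptyset$.
By Jensen's inequality this lowers $u$ by at most $Cxs\eps\log(1/\eps)$, so all points remain admissible.
\end{proof}

\begin{corollary}\label{Cor_lit}
Suppose that $\So>0$ and that $\eps>0$ is small.
Fix $\theta\in(0,\theta_0)$.
For large $n$ and $2m\leq(1-\theta)dn$, the probability that $\G(n,m)$ has a colouring satisfying all selected literals is at least $\exp(-\eps^{49}n)$.
\end{corollary}
\begin{proof}
The probability decreases with $m$.
Suppose that the claim fails along a sequence $n=L$, and take a scaling limit along it with $x=\eps^{50}$.
Choose a point of differentiability with $1<s<1+\theta/4$ and $1-2t/(ds)<\theta/4$.
Let $n',m'$ be given by Proposition~\ref{Prop_cavity}(ii).
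With tilted probability at least $1/2$ there is a state with $|I|\leq C\eps^{50}n'$.
As $Z\leq(2q)^{n'}$ and $F(n',m')\geq1$, this event has untilted probability at least $\exp(-C\eps^{50}n')$.

There are $\exp(C\eps^{50}\log(1/\eps)n')$ choices of $I$ at most.
For a fixed $I$, with probability at least $2^{-|I|}$ no literal on $I$ is selected, independently of everything else.
So all selected literals can be satisfied with probability at least $\exp(-C\eps^{50}\log(1/\eps)n')$.
Now delete the last $n'-L$ vertices.
Given its number $m''$ of edges the remaining graph is $\G(L,m'')$, and always $2m''\geq(1-\theta)dL$.
This is a contradiction.
\end{proof}

\subsection{Absorption}\label{Sec_absorb}
The high power of $\eps$ in Corollary~\ref{Cor_lit} allows us to boost the probability to $1-o(1)$.
We do so in Section~\ref{Sec_conc}.

\begin{proposition}\label{Prop_boost}
Suppose that $\So>0$ and that $\eps>0$ is small.
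Declare each vertex {\em special} independently with probability $\eps/2$.
If $2m\leq(1-\eps^3)dn$, then \whp\ $\G(n,m)$ with its loops deleted has a colouring in which no special vertex has a colour from $[14]$.
\end{proposition}

The reserved colours let us get rid of the cavities.

\begin{corollary}\label{Cor_absorb}
If $\So>0$ then $\chi(\GG(n,d))\leq q$ \whp
\end{corollary}
\begin{proof}
It suffices to colour $G=\G(n,dn/2)$ \whp, ignoring loops.
Let $W$ consist of the last $\lfloor\eps^{5/2}n\rfloor$ vertices.
The graph $G[W]$ is subcritical.
So \whp\ each of its components has at most one cycle, and at least half of its vertices are isolated.
Condition on the pairs of slots inside $W$.

From each of at least $|W|/3$ isolated vertices of $G[W]$ set aside one slot, in such a way that an even number of the slots leading out of $W$ remain.
Pair up these remaining slots by a fixed rule.
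For each pair, join the two partner slots outside $W$ by a new edge.
Let $M$ be the set of new edges and let $G'=(G-W)\cup M$.
Then $G'$ is distributed as $\G(n-|W|,m)$ with at least $|W|/3$ cavities, so Proposition~\ref{Prop_boost} applies to it.
Given $G'$, the set $M$ is a uniformly random edge set of a prescribed size, which is at most $d|W|$.

Mark each slot of $G'$ independently with probability $\eps/(2d)$.
The vertices with a marked slot can be coupled to be special.
The edges with two marked slots form a binomial random set of density $\eps^2/(4d^2)$, which is much larger than $\eps^{5/2}$.
So we can couple $M$ to lie in this set \whp\
Hence, \whp\ $G-W$ has a colouring in which all endpoints of $M$ avoid $[14]$.
Colour the non-trivial components of $G[W]$ with colours $1,2,3$.
An isolated vertex of $G[W]$ has at most one neighbour with a colour from $[14]$, so it can take colour $1$ or~$2$.
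\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
Let $d^\circ$ be the largest degree with $\So>0$.
By \eqref{eqwindow} it exists and $d^\circ-1\geq d_-$.
Corollary~\ref{Cor_absorb} covers the degrees $d^\circ$ and $d^\circ-1$.
A decreasing property that holds \whp\ in $\GG(n,d)$ also holds \whp\ for the smaller degrees $d'\geq3$ of the same parity, by contiguity~\cite[Section~9.5]{JLR}.
So $\chi(\GG(n,d))\leq q$ \whp\ for all $3\leq d\leq d^\circ$, and \eqref{eqACG} shows that $d^\circ<d_q$.
By Lemma~\ref{Lem_tie} the complexity at degree $d^\circ+1$ is strictly negative.
Thus $d_q=d^\circ+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_LD}]
For $d<d_q$ both sides vanish by Theorem~\ref{Thm_main}.
For $d\geq d_q$ we have $\Sigma_{d,q}=\So<0$.
The upper bound follows from $\pr[N>0]\leq\E N$ and Corollary~\ref{Cor_moments} by letting $\theta\to0$.

For the lower bound, call a pairing {\em fit} if it has a colouring with $\imb(\sigma)\leq\zeta^2$.
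By Corollary~\ref{Cor_moments} and Proposition~\ref{Prop_first}(i), $\G(n,m)$ is fit with probability at least $\eul^{n(\So-C\theta-o(1))}$.
Inserting the missing edges costs a factor of at most $2^{\theta dn}$.
Letting $\theta\to0$, we see that $\G(n,dn/2)$ is fit with probability at least $\eul^{n\So-o(n)}$.

It remains to remove parallel edges.
Let $M_j$ be the number of fit perfect pairings with $j$ surplus edges, that is, with $dn/2-j$ adjacent pairs of vertices.
Fix a small $\delta>0$.
Exposing the pairs one by one shows that $j>\delta n$ has probability $n^{-\Omega(n)}$.
If $1\leq j\leq\delta n$, take a parallel edge $aa'$.
At least $dn/2$ oriented edges $(v,v')$ have the property that replacing $aa',vv'$ by $av,a'v'$ keeps the colouring proper and lowers $j$ by exactly one.
The inverse operation is determined by two slots of adjacent vertices, for which there are at most $d^3n$ choices.
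So $M_j\leq2d^2M_{j-1}$ and $\sum_{j\leq\delta n}M_j\leq\eul^{C\delta n}M_0$.
Let $\delta\to0$.
\end{proof}

\section{First moment estimates}\label{Sec_first}

Label the vertices by elements of a finite set $\Omega$, with empirical distribution $\rho$.
The labels of the randomly ordered slots are i.i.d.\ with law $\rho$, conditioned on having empirical distribution $\rho$.
This event has probability at least $(dn+1)^{-|\Omega|}$.
Hence, for a symmetric $\psi:\Omega^2\to[0,1]$, the expected sum of $\prod_{\text{edges}}\psi$ over all such labellings is at most
\begin{equation}\label{eqfirst}
\eul^{nH(\rho)+o(n)}(\rho^T\psi\rho)^m.
\end{equation}
There are only polynomially many $\rho$.
By the {\em exponent} of a quantity we mean its logarithm divided by $n$.
We replace $m/n$ by $d/2$ in exponents; the error $C\theta$ is absorbed by the slack in the estimates.

\subsection{Tame and rigid colourings}
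\begin{proof}[Proof of Proposition~\ref{Prop_first}(i)]
If $\sigma$ has class densities $r$ then $\|r\|^2=1/q+\imb(\sigma)/q^2$.
So such colourings have exponent at most
\begin{equation}\label{eqimb}
H(r)+\frac d2\log(1-\|r\|^2)\leq f-\frac{d\imb(\sigma)}{2q^2}.
\end{equation}
This deals with $\imb(\sigma)>\zeta^2$.

Now consider $\sigma$ with $\imb(\sigma)\leq\zeta^2$ and a shift with at most $n/(5q)$ vertices per class.
Let $\rho_{ac}$ be the density of the vertices of colour $a$ with target $c$, and let $w=\sum\rho_{ac}$.
Let $\rho_c$ be the density of the unshifted vertices of colour $c$.
Apply \eqref{eqfirst} with weight $0$ for monochromatic edges and weight $1/\ell$ for defects.
Shifts with at most $jn$ defects then have exponent at most
\[
f+j\log\ell+\sum_{a,c}\rho_{ac}\log(\eul p_{ac}/\rho_{ac}),\qquad p_{ac}=r_a\exp(-d(1-1/\ell)\rho_c).
\]
We have $q\rho_c\geq1-y_c$, where $y_c=|qr_c-1|+q\sum_b\rho_{cb}\leq0.21$ and $\sum_cy_c\leq\sqrt q+qw$.
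Therefore $p_{ac}=O_q(q^{2y_c-3})$.
By convexity $q^{2y_c}\leq1+5q^{0.42}y_c$, and so $\eul\sum p_{ac}\leq O_q(1/q)+w/2$.
Moreover, every row and column of $(p_{ac})$ sums to $O_q(q^{-1.58})$.

We use the inequality $\rho\log(\eul p/\rho)\leq\eul^{1+h}p-(1+h)\rho$.
With $h=0$ it bounds the exponent by
\begin{equation}\label{eqshift}
f+j\log\ell+O_q(1/q)-w/2.
\end{equation}
If a row or column of $(\rho_{ac})$ sums to at least $\zeta/q$, we take $h=\ell/2$ on that line and gain a further $\zeta\ell/(2q)$.
For $j=5\zeta/q$ these bounds prove the first assertion.

By Stirling's formula the expected number of colourings is at least $\eul^{nf-o(n)}$, cf.~\cite{AMoore}.
So the same holds for tame colourings.
By \eqref{eqshift} with $j=0$, pairs of tame colourings in a common cluster have exponent at most $f+O_q(1/q)$.
The bound on $\E N$ follows by Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{Lem_rigid}
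Fix one or two maps $[n]\to[q]$ of imbalance at most $\zeta^2$, with joint empirical distribution $\rho$.
Let $p(\rho)$ be the probability that two independent samples from $\rho$ differ in every coordinate.
The probability that the maps are colourings and that the first one is rigid is at most $p(\rho)^m\exp(-n(g-q^{-1.2})+o(n))$.
\end{lemma}
\begin{proof}
We may assume that $d\leq3q\ell$, as otherwise $g\leq q^{-2}$.
Let $\nu_0$ be $\rho\otimes\rho$ conditioned on differing in every coordinate.
The label pairs of the edges have a given empirical distribution $\nu\ll\nu_0$ with probability at most $p(\rho)^m\exp(-m\KL(\nu\|\nu_0)+o(n))$.
This suffices if $\KL(\nu\|\nu_0)\geq q^{-2}$.
Otherwise $\|\nu-\rho\otimes\rho\|_1=O_q(1/q)$ by Pinsker's inequality.
Let $\pi_{\omega b}$ be the fraction of slots of label $\omega$ whose partner has colour $b$ under the first map.
Then $\sum_{\omega,b}\rho_\omega|\pi_{\omega b}-1/q|=O_q(q^{-1/2})$.
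So for $\omega\sim\rho$ and uniform $b$ we have $q\pi_{\omega b}\leq1+q^{-1/4}$ with probability $1-O_q(q^{-1/4})$.

Given $\nu$, the partner colours are arranged uniformly on the slots of each label, independently for distinct labels.
At the cost of a polynomial factor we may treat all slots as independent.
By \eqref{eqmissing}, a vertex of label $\omega$ and first colour $a$ then violates rigidity with probability at least $s_\omega/(1+s_\omega)$, where $s_\omega=\sum_{b<a}(1-\pi_{\omega b})^d$.
The $\rho$-average of this probability is at least $g(1-O_q(\ell q^{-1/4}))$.
\end{proof}

\subsection{Pairs of colourings}
For an overlap matrix $\rho$ with marginals $r,r'$ let
\[
f(\rho)=H(\rho)+\frac d2\log p(\rho),\qquad p(\rho)=1-\|r\|^2-\|r'\|^2+\|\rho\|^2.
\]

\begin{lemma}\label{Lem_pairs}
Let $d\in[d_-,d_+]$ be real and suppose that both marginals have imbalance at most $q^{-1/10}$.
Then one of the following holds.
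\begin{enumerate}[(a)]
\item After a permutation of the columns, all diagonal entries of $\rho$ are $(1+o_q(1))/q$.
\item All entries are at most $\zeta/q$, the trace is at most $q^{-1/2}$, and $f(\rho)\leq2f+o_q(1/q)$.
\item $f(\rho)\leq2f-0.6/q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P=q\rho$ and $y=\|P\|^2-1\in[0,q]$.
As $\|r\|^2,\|r'\|^2\geq1/q$,
\[
G:=q(2f-f(\rho))\geq\sum_{a,b}P_{ab}\log(qP_{ab})-\Lambda,\qquad\Lambda=\frac{dq}2\log\Big(1+\frac y{(q-1)^2}\Big).
\]
Since $dq/(2(q-1)^2)=\ell+3\ell/(2q)+O_q(1/q)$, we have the two bounds
\begin{equation}\label{eqLambda}
\Lambda\leq\ell(1+2/q)y,\qquad\Lambda\leq\ell y+\ell\Big(\frac{3y}{2q}-\frac{y^2}{2q^2}\Big)+O_q(1)\leq\ell\|P\|^2+O_q(1).
\end{equation}
Write row $a$ of $P$ as $R_ap_a$ with a probability vector $p_a$.
Call the row {\em peaked} if $p_a$ has an entry $1-e_a\geq0.6$.
Distinct peaks lie in distinct columns.
Let $s$ be the number of peaked rows and let $t=q-s$.
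Put $w_b=1$ if column $b$ contains a peak and $w_b=w=q^{0.1}$ otherwise.
Let $W=s+tw$ and $\pi_b=w_b/W\leq q^{-0.9}$.
For $\lambda\in\{\ell,\ell(1+2/q)\}$, as $\sum R_a\log R_a\geq0$,
\[
G_\lambda:=\sum_{a,b}P_{ab}\log(qP_{ab})-\lambda\|P\|^2\geq\sum_bqr'_b\log w_b+\sum_aR_ag_a,\qquad
g_a=\sum_bp_{ab}\log\frac{qp_{ab}}{w_b}-\lambda R_a\|p_a\|^2.
\]

Suppose that row $a$ is not peaked.
The ratio $(p\log(p/\pi)-p+\pi)/(p-\pi)^2$ decreases in $p$ and in $\pi$, and exceeds $1.4\ell$ at $p=0.6$, $\pi=q^{-0.9}$.
So $\KL(p_a\|\pi)\geq1.4\ell\|p_a-\pi\|^2$.
Also $\|p_a\|^2\leq\|p_a-\pi\|^2+2\|\pi\|_\infty-1/q$.
Hence
\[
g_a\geq\log(q/W)+\tfrac14\KL(p_a\|\pi)-\lambda R_a(2\|\pi\|_\infty-1/q).
\]
If row $a$ is peaked then $\|p_a\|^2\leq1-2e_a(1-e_a)$, and the log-sum inequality gives
\begin{align*}
g_a&\geq\ell-\lambda R_a+e_a\big(2\lambda R_a(1-e_a)-\log W-1+\log e_a\big)\\
&\geq\ell-\lambda R_a-O_q(W/q^2)+0.09\,\ell e_a\one\{e_a\geq1/\ell\}.
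\end{align*}
For $e_a<1/\ell$ the last step uses that the bracket is at least $\log(e_aq^2/W)-4$.

Over any set of $s$ or $t$ indices, the sums of $R_a$, of $R_a^2$ and of $qr_b'$ differ from the size of the set by $O_q(q^{-1/20})(1+\min\{s,t\})$.
Summing the row bounds therefore yields
\[
G_\lambda\geq t\log\frac{qw}W-\lambda t\Big(2\|\pi\|_\infty-\frac1q\Big)-(\lambda-\ell)s-O_q\Big(\frac{sW}{q^2}\Big)-o_q(1+\min\{s,t\})+X,
\]
where $X=\frac15\sum_{\text{not peaked}}\KL(p_a\|\pi)+0.08\,\ell\sum_{\text{peaked}}e_a\one\{e_a\geq1/\ell\}$.

Assume that (c) fails, so that $G<0.6$.
If $t<\sqrt q$, take $\lambda=\ell$.
Then $W\leq2q$, and the second bound in \eqref{eqLambda} gives $G\geq0.09\,\ell t+X-O_q(1)$.
So $t=0$ and all $e_a$ are $O_q(1/\ell)$, which is (a).

If $t\geq\sqrt q$, take $\lambda=\ell(1+2/q)$, so that $G\geq G_\lambda+\lambda$.
We have $\|\pi\|_\infty\leq1/t$ and $\log(qw/W)\geq(1-1/w)s/q$.
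Thus $G\geq(1-o_q(1))st/q+X-o_q(1)$.
This forces $s=0$, $G\geq-o_q(1)$ and $\sum_{a,b}(p_{ab}-1/q)^2\leq4/\ell$.
Now (b) follows, using Cauchy--Schwarz for the trace.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_first}(ii)--(iv)]
A tame cluster that is not good contains a rigid colouring of imbalance between $q^{-1/10}$ and $\zeta^2$.
By \eqref{eqimb} and Lemma~\ref{Lem_rigid} these have exponent at most $f-g+q^{-1.2}-dq^{-2.1}/2$.
With part (i) and Proposition~\ref{Prop_asym} this gives (ii).

Represent each good cluster by a rigid colouring of imbalance at most $q^{-1/10}$.
In case (a) of Lemma~\ref{Lem_pairs} two clusters are equivalent, and in case (b) they are orthogonal.
By Lemma~\ref{Lem_rigid} and \eqref{eqwindow}, case (c) has exponent at most $2f-0.6/q-g+q^{-1.2}=2\So-(0.1-o_q(1))/q$.
This gives (iii).

Since $p(\rho)\leq1-1/q$, the difference $f(\rho)-f$ is non-increasing in $d$.
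At $d=d_+$ it is at most $-(2-o_q(1))/q$ outside case (a).
As $g\leq(1/2+o_q(1))/q$, part (iv) follows.
\end{proof}

\section{The cavity equations}\label{Sec_cavity}

\subsection{Proof of Proposition~\ref{Prop_Lip}}\label{Sec_Lip}
Let $G'$ arise from $G$ by adding a bounded number of edges and vertices, and let $\cC$ be a tame cluster of $G$.
The colourings of $G'$ that extend a member of $\cC$, if there are any, form exactly one cluster of $G'$.
Indeed, they have diameter at most $2\zeta+o(1)$ and are at distance at least $1/10-o(1)$ from all other colourings.

The states of $G$ and $G'$ that do not come from tame clusters of $G$ have a total weight $Y$ whose mean has exponent at most $f-\ell^{1/3}/q+\gamma$.
Consider $Z^x$ times the average of a bounded function of boundedly many states.
Discarding the weight $Y$ changes this by $O(Y^x)$ if $x\leq1$, and by $O(q^{(x-1)n}Y)$ if $x>1$.
In expectation the change is $o(F_n^-)$.
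Below we suppress such errors.

It follows that $F(n,m+1)\leq F(n,m)$.
Under an insertion each state keeps a colouring with probability at least $1-3/q$.
Colourings from distinct tame clusters remain in distinct clusters, unless they cease to be tame.
The surviving fraction $\xi\in[0,1]$ of the weight satisfies $\E[\xi^x]\geq(\E\xi)^{\max\{1,x\}}$.
So
\begin{equation}\label{eqLipm}
(1-4/q)F(n,m)\leq F(n,m+1)\leq F(n,m).
\end{equation}
Given that its last vertex has degree $D$ and no loop, $\G(n+1,m)$ arises from $\G(n,m-D)$ by joining a new vertex to the first $D$ cavities.
This multiplies $Z$ by at most $1+\gamma$, and it leaves $Z$ unchanged if $D=0$ and no literal is selected at the new vertex.
Hence $\theta^dF(n,m)/2\leq F(n+1,m)\leq CF(n,m)$.
The proposition follows from the Arzel\`a--Ascoli theorem and $Z\leq(2q)^n$.\qed

\subsection{The limiting measure}
For the rest of this section and the next, fix an admissible point $(s,t)$ at which $u$ is differentiable.
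Write $\nabla u(s,t)=(\log a,\log b)$.
Near this point $F_n^-$ is exponentially smaller than $F$, and \eqref{eqLipm} gives $1-4/q\leq b\leq1$.

There is a $C^1$ function $\phi$ such that $u-\phi$ has a strict local maximum at $(s,t)$~\cite[Section~10.1.2]{Evans}.
Draw $(n,m)$, with $(n,m)/L$ in a small disc of admissible points around $(s,t)$, with probability proportional to $F(n,m)\exp(-L\phi(n/L,m/L))$.
Then draw the graph and the literals from the tilted law.
From now on $\E$ and `\whp' refer to this experiment.
We have $(n,m)/L\to(s,t)$ in probability.
So a shift of $(n,m)$ by a fixed $(i,j)$ multiplies $\exp(-L\phi)$ by $a^{-i}b^{-j}+o(1)$.

Draw a state $(\cC,I)$ and a uniformly random {\em representative} $\sigma\in\cC_I$.
Read the colourings in $\cC_I$ along the sequence of cavities, padded with a constant.
This yields a non-empty closed set $S\subset[q]^\NN$ with a point $\sigma\in S$.
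Such pairs form a compact space, in which convergence means convergence of all finite projections.
The law of $(S,\sigma)$, given the graph, the literals and the order of the cavities, is a random measure on this space.
Along a subsequence it converges in distribution to a random measure $\mu$.
The law of $\mu$ is invariant under finite permutations of the {\em sites} $i\in\NN$.
By continuity it is invariant under all permutations and under passing to a subsequence of the sites.
In the limit, $\E$ includes the draw of $(S,\sigma)$ from $\mu$.

Let $B$ be an independent copy of $B_v$ and put
\[
T_{D,B}S=\{(c,\tau_{D+1},\tau_{D+2},\dots):\tau\in S,\ c\notin B\cup\{\tau_1,\dots,\tau_D\}\}.
\]
Take the image of $\mu$ under $T_{D,B}$ and, if $B\neq\emptyset$, add $\gamma$ times its image under $T_{D,\emptyset}$.
Discard the mass on the empty set.
Let $\cZ_D$ be the remaining mass, let $\cZ_D^{\rm ex}\leq\gamma$ be the part that comes from the second image, and let $\mu_D$ be the normalised measure.
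Let $\cZ_{\rm e}=\mu(\exists\tau\in S:\tau_1\neq\tau_2)$.
Finally, put
\[
w_D=\pr[\Bin(d-1,1-\theta)=D]\,a^{-1}b^{-D},\qquad\hat w_D=\pr[\Bin(d,1-\theta)=D]\,a^{-1}b^{-D}.
\]
Terms with $\cZ_D=0$ are read as zero.

\begin{lemma}\label{Lem_cavity}
For every bounded measurable function $h$ of the $S$-marginal of $\mu$,
\begin{equation}\label{eqcavity}
\E[h(\mu)]=\sum_Dw_D\E[\cZ_D^xh(\mu_D)].
\end{equation}
Moreover,
\begin{equation}\label{eqab}
b=\E[\cZ_{\rm e}^x],\qquad1=\sum_D\hat w_D\E[\cZ_D^x],\qquad
\lim_L\E\langle|I|/n\rangle=\sum_D\hat w_D\E[\cZ_D^{x-1}\cZ_D^{\rm ex}].
\end{equation}
\end{lemma}
\begin{proof}
It suffices to treat polynomials $h$ in the probabilities of finite projections.
Under the untilted law, the owner of the first cavity has a degree $D$ that is asymptotically $\Bin(d-1,1-\theta)$.
If it has a loop then $Z=0$.
Whatever the graph, it is unlikely to own another of the first boundedly many cavities.
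Given $D$, it is joined to $D$ random cavities of a copy of $\G(n-1,m-D)$.
By Section~\ref{Sec_Lip}, adding it multiplies $Z$ by $\cZ_D$ and turns the measure into $\mu_D$.
The shift of $(n,m)$ contributes $a^{-1}b^{-D}$.
Since $\cZ_D^xh(\mu_D)$ is continuous in $\mu$, we obtain \eqref{eqcavity}.
For \eqref{eqab} remove the last edge or the last vertex instead.
\end{proof}

\subsection{A priori bounds}
\begin{lemma}\label{Lem_bulk}
A random state has a tame cluster \whp\
In regimes (II) and (III), two independent states have orthogonal clusters \whp
\end{lemma}
\begin{proof}
In this proof only, expectations are untilted.
A family of $k$-tuples of states with total weight $Y$ has tilted probability $\E[Z^x\min\{1,Y/Z^k\}]/F$.

In regime (II) the numerator is at most $(\E Y)^{x/k}$.
For equivalent pairs it is at most $(q!\eul^{\gamma n})^x$, as $Y\leq q!\eul^{\gamma n}Z$.
The claim follows from Proposition~\ref{Prop_first}(ii),(iii) and $F\geq\exp(xn\underline\Sigma)$.

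In the other regimes $Z=N$ is an integer.
So the numerator is at most $q^{(x-1)n}\E Y$ for $k=1$ and at most $\E Y$ for $k=2$.
Regime (I) follows from Proposition~\ref{Prop_first}(i).
In regime (III), $F$ is exponentially larger than $\E N$, which takes care of the equivalent pairs.
For the rest we use Proposition~\ref{Prop_first}(ii),(iii), $\So<0$ and $\E N\geq\eul^{n(\So-C\theta-o(1))}$.
The last bound only relies on regime (I).
\end{proof}

Since the cavities are few, Lemma~\ref{Lem_bulk} does not directly say anything about them.
The next lemma transfers its content to $\mu$.
Densities of sites exist by exchangeability.
Site $i$ is {\em frozen to $c$} if $\tau_i=c$ for all $\tau\in S$.

\begin{lemma}\label{Lem_apriori}
Almost surely, for each colour $c$ the sites with $\sigma_i=c$ and the sites frozen to $c$ both have density $(1+o_q(1))/q$.
In regimes (II) and (III), almost surely two independent samples from $\mu$ satisfy $\sigma_i=\sigma_i'=c$ on a set of density $o_q(1/q)$, and $\sigma_i=\sigma_i'$ on a set of density at most $q^{-1/3}$.
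\end{lemma}
\begin{proof}
We prove the corresponding statements \whp\ for the fractions of cavities in the finite graph $G$.
Let $r_c$ be the fraction of cavities of colour $c$ under the representative $\sigma$.

Fix $j$ and obtain $G^+$ by pairing up the first $2j$ cavities.
Let $\cZ\leq1$ be the fraction of the weight that survives.
Let $\cE$ be an event concerning the new edges and $k\leq2$ states which implies that these states survive.
As in Lemma~\ref{Lem_cavity},
\begin{equation}\label{eqreverse}
\E[\cZ^{x-k}\langle\one_\cE\rangle]=b^j\,\pr^+[\cE]+o(1).
\end{equation}
Under $\pr^+$ we first draw $G^+$ and its states from our experiment, and then designate $j$ uniformly random oriented edges as new.
As $\langle\one_\cE\rangle\leq\cZ^k$, the left side is at least $(\E\langle\one_\cE\rangle)^{\max\{1,x\}}$.
We obtain the following principle.
\begin{quote}
$(*)$ Suppose that for every $j$ we have $\pr^+[\cE]\leq C\beta^j+o(1)$, while $\cE$ has probability at least $p^j-o(1)$ given $G$, the states and their representatives.
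Then $p^{\max\{1,x\}}\leq b\beta+o(1)$ \whp
\end{quote}
By Lemma~\ref{Lem_bulk} and \eqref{eqlists}, a random vertex or a random endpoint of an edge of $G^+$ has $c$ in its list with probability $(1+o_q(1))/q$.
It is frozen to $c$ with probability $(1+o_q(1))/q$ as well.

{\em Step 1: $\max_cr_c\leq0.9$.}
In regime (II), add $j$ vertices of degree $d$ without literals instead of $j$ edges.
Then \eqref{eqreverse} holds with $(\hat w_d\pr[B=\emptyset])^{-1}$ in place of $b$.
This number is at most $2$, because $a\leq(1+\gamma)b^{-d}$ by \eqref{eqab}.
With probability $(1-r_c)^{dj}-o(1)$ all new vertices can be given colour $c$, and then they have $c$ in their lists.
So $(1-r_c)^d\leq3/q$.
As $d\leq d_+$, this gives $r_c\geq0.49/q$ for all $c$, which suffices.

Now let $x\geq1$.
Let $\cH$ be the event that for some $c$, some colouring in the cluster gives colour $c$ to a fraction $0.8$ of the cavities or more, but to none of the first $j$.
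Join these $j$ cavities to $j$ further ones.
Given $\cH$, with probability at least $0.8^j-o(1)$ all of the latter have colour $c$.
So \eqref{eqreverse} yields $\E\langle\one_\cH\rangle\leq q(2/q)^j+o(1)$.
If the representative in $G^+$ has $r_c>0.9$, then each new edge has an endpoint whose colour is not $c$.
So $\cH$ occurs for one of the $2^j$ choices of endpoints.
By \eqref{eqreverse} the probability that $\max_cr_c>0.9$ is therefore at most $q(4/(qb))^j+o(1)$.
Let $j\to\infty$.

{\em Step 2: upper bounds.}
Let $\cX$ be a set of cavities of density $\xi$.
Let $\cE$ be the event that all first endpoints of new edges are in $\cX$ and that the representatives stay proper.
In $(*)$ we can take $p=\xi(1-kr_{\max})$, where $r_{\max}$ is the largest class density of the representatives.
For $\cX=\{\sigma=c\}$ we have $\beta=(1+o_q(1))/q$.
By Step 1 we first get $r_c\leq11/q$ for all $c$, and then $r_c\leq(1+o_q(1))/q$.

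In regimes (II) and (III) we also take $\cX=\{\sigma=c,\sigma'=c'\}$ and $\cX=\{\sigma=\sigma'\}$.
The lists of the first endpoints in the two clusters of $G^+$ then contain $c$ and $c'$, or intersect, respectively.
Orthogonality and \eqref{eqlists} allow $\beta=6\zeta/q$ and $\beta=2q^{-1/2}$.
This proves the second assertion, and more generally that $\{\sigma=c,\sigma'=c'\}$ has density $o_q(1/q)$.

{\em Step 3: unfrozen cavities.}
Let $\cX$ consist of the cavities of colour $c$ that are not frozen in the cluster of $G$.
To bound $\pr^+[\cE]$, fix $G^+$ and a tame colouring $\sigma^+$ in its cluster.
Call a $j$-tuple $R$ of oriented edges {\em loose} if every first endpoint $v$ has $c$ in its list in $G^+$ and has a witness.
A witness is a colouring $\tau$ of $G^+-R$ with $\dist(\tau,\sigma^+)\leq2\zeta$, $\tau_v\neq\sigma_v^+$ and $c\in\{\tau_v,\sigma^+_v\}$.
If $\cE$ occurs and the cluster of $G$ is tame, the new edges form a loose tuple.

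We build a vertex set $T$ and a shift of $\sigma^+$ greedily.
While some loose tuple has at least $j/2$ distinct first endpoints outside $T$, add these to $T$ one at a time.
Each time, unite the current shift with that of the witness, and let the new member of $T$ keep the target from its own witness.
There are never more than $2|T|+j$ defects.
Each vertex of $T$ has colour $c$ or target $c$.
By induction, tameness keeps the shift below $\zeta n/q$ vertices per class and keeps $|T|<2\zeta n/q$.
In the end every loose tuple with distinct first endpoints has at least half of them in $T$.
Hence $\pr^+[\cE]\leq2^j(3\zeta/q)^{j/2}(2/q)^{j/2}+o(1)$.
By $(*)$ the density of $\cX$ is $o_q(1/q)$.

{\em Step 4: lower bounds.}
Below $\bar z$ denotes a number of the form $1-(1-o_q(1))/q$.
By Step 3 a fraction $1-o_q(1)$ of the cavities is frozen.
So a new edge joins two cavities frozen to the same colour with probability at least $1-\bar z$, and $b\leq\bar z^{\min\{1,x\}}$.
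Let $\cE$ be the event that $\sigma$ stays proper and that no first endpoint has colour $c$.
Here we can take $p=1-r_c-\|r\|^2\geq1-r_c-(1+o_q(1))/q$.
No first endpoint is frozen to $c$ in $G^+$, so $\beta=\bar z$.
If $x\geq1$ then $(*)$ gives $p^x\leq\bar z^2+o(1)$.

If $x<1$, consider a second state.
By Step 2, all but a fraction $o_q(1)$ of the edges between cavities that are frozen to a common colour in the second state are compatible with $\cE$.
So \whp\ the conditional mean of $\cZ$, given $G$, the first state, $\sigma$ and $\cE$, is at most $\bar z^j+o(1)$.
By Jensen's inequality and \eqref{eqreverse}, $\bar z^{j(x-1)}\E\langle p^j\rangle\leq\bar z^{jx}\bar z^j+o(1)$.
Hence $p\leq\bar z^2+o(1)$ \whp\
In both cases $r_c\geq(1-o_q(1))/q$.
Together with Steps 2 and 3 this proves the first assertion.
\end{proof}

\section{Contraction}\label{Sec_contr}

We now solve \eqref{eqcavity}.
Two things have to be excluded.
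A few sites might influence many others inside a cluster, and distinct clusters might be weakly correlated.

\subsection{Fragile sites}
Put $X_i=c$ if site $i$ is frozen to $c$, and $X_i=*$ otherwise.
Call a colour $c$ {\em forcible} at $i$ if there are $\tau\in S$ and a finite $J\not\ni i$ such that every member of $S$ that agrees with $\tau$ on $J$ has colour $c$ at $i$.
If $X_i=*$ let $K_i$ be the set of forcible colours; otherwise let $K_i=\emptyset$.
Call $i$ {\em fragile} if $K_i\neq\emptyset$.
Let $m_c$ be the density of the sites frozen to $c$, and let $\kappa$ be the average of $|K_i|$ over all sites.

Given $D$, let $A=[q]\setminus\{X_1,\dots,X_D\}$.
Call $S$ {\em clean} if $A\cap K_j=\emptyset$ for all $j\leq D$, and {\em dirty} otherwise.
We index the sites of $S'=T_{D,B}S$ by $0,D+1,D+2,\dots$ and mark quantities that refer to $S'$ with a prime.

\begin{lemma}\label{Lem_fragile}
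The following hold almost surely.
\begin{enumerate}[(a)]
\item If $S'\neq\emptyset$ and $i>D$, then $K_i'\subset K_i$, and $X_i'=X_i$ unless $i$ is fragile. Also $K_0'\subset A$.
\item If $B=\emptyset$ and $S$ is clean, then $S'=A\times S|_{>D}$. If moreover $A\neq\emptyset$, then $K_0'=\emptyset$ and $(X_i',K_i')=(X_i,K_i)$ for $i>D$.
\item If some $c\notin B$ differs from $\sigma_j$ for all frozen or fragile $j\leq D$, then $S'\neq\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
A colour that is forcible at $i>D$ in $S'$ is forcible in $S$, because we can fix the sites $1,\dots,D$ as well.
This gives (a).
For (b), let $c\in A$ and fix any finitely many sites beyond $D$ according to a member of $S$.
Since $c$ is not forcible at any $j\leq D$, we can fix these $D$ sites one after another to colours other than $c$.
The product formula follows by compactness.
The sets $K_i$ computed in $S|_{>D}$ are contained in those of $S$ and have the same law, so they coincide almost surely.
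For (c), first fix the frozen and fragile sites $j\leq D$ according to $\sigma$, and then proceed in the same way.
\end{proof}

Suppose that $B=\emptyset$.
Then $K_0'=\emptyset$ unless $S$ is dirty and $|A|\geq2$.
So $|K_0'|$ is at most twice the number of pairs of distinct $c,c'\in A$ with $c\in K_1\cup\dots\cup K_D$.
Given their empirical distribution, the $(X_j,K_j)$ are i.i.d.
Hence, the conditional probability of being dirty and the conditional mean of $|K_0'|\one\{S'\neq\emptyset\}$ are at most
\begin{equation}\label{eqdirty}
D\kappa\max_c(1-m_c)^{D-1}\qquad\text{and}\qquad2Dq\kappa\max_{c\neq c'}(1-m_c-m_{c'})^{D-1}.
\end{equation}

Taking $h=1$ in \eqref{eqcavity} shows that
\begin{equation}\label{eqw}
w_D,\hat w_D\leq3/\E[\cZ_{d-1}^x],\qquad\sum_{D<d-1}w_D\leq3d\theta/\E[\cZ_{d-1}^x].
\end{equation}

\subsection{Regime (I)}
\begin{lemma}\label{Lem_I}
In regime (I), almost surely no site is fragile, and the $X_i$ are conditionally i.i.d.\ and symmetric with a parameter $\alpha$ such that $|\alpha-\alpha^*|\leq C\theta$.
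\end{lemma}
\begin{proof}
For linear $h$, equation \eqref{eqcavity} says that the law of $S$ is $\sum_Dw_D\pr[T_{D,\emptyset}S\in\cdot\,]$, restricted to non-empty sets.
Lemma~\ref{Lem_apriori} and \eqref{eqmissing}, applied to $\sigma$, give $\E\cZ_{d-1}\geq q\eul^{-(1+o_q(1))d/q}$.
So \eqref{eqdirty} and \eqref{eqw} yield
\[
\E\kappa\leq(d\eul^{-(1-o_q(1))d/q}+C\theta)\,\E\kappa.
\]
The factor is less than one, so $\kappa=0$.

Therefore $T_{D,\emptyset}$ does not change $m=(m_c)$, and we may condition on $m$.
For almost every $m$,
\[
1=\sum_Dw_D\pr[A\neq\emptyset\mid m],\qquad m_c=\sum_Dw_D\pr[A=\{c\}\mid m].
\]
If $m_c>m_{c'}$, then swapping the two colours shows that $\pr[A=\{c\}\mid m]\leq\pr[A=\{c'\}\mid m]$, a contradiction.
So all $m_c$ equal $(1-\alpha)/q$ for some $\alpha=o_q(1)$.
The two equations give $|\alpha-\Phi(\alpha)|\leq C\theta$, and we conclude by Proposition~\ref{Prop_asym}.
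\end{proof}

\subsection{Conditional marginals}
The following lemma is of a standard type in the theory of exchangeability, cf.~\cite{Kallenberg}.

\begin{lemma}\label{Lem_exch}
Let $\Omega$ be finite and let $\nu$ be a random probability measure on $\Omega^\NN$ whose law is invariant under permutations.
Let $T\sim\nu$ and $\pi_i=\nu(T_i\in\cdot\mid T_j,\,j\neq i)$.
Then the following hold almost surely.
\begin{enumerate}[(a)]
\item For each infinite $J\not\ni i$ we have $\pi_i=\nu(T_i\in\cdot\mid T_J)$.
Hence, given $\nu$ and $T_J$, the $T_i$ with $i\notin J$ are independent with laws $\pi_i$.
\item For any map $\varphi$ on $\Omega$, the corresponding conditional laws for the sequence $(\varphi(T_i))$ are the images of the $\pi_i$ under $\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By invariance, $\E\|\nu(T_i\in\cdot\mid T_J)\|^2$ is the same for all infinite $J\not\ni i$ with infinite complement.
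So the conditional laws agree for nested sets of this kind.
Martingale convergence gives (a).

For (b), fix such a $J$ and a value $\omega$ of $\varphi$.
For $i\notin J$ let $p_i$ and $p_i'$ be the conditional probabilities of $\varphi(T_i)=\omega$ given $T_J$ and given $(\varphi(T_j))_{j\in J}$.
By (a), for $i\neq i'$ the products $p_ip_{i'}$, $p_i'p_{i'}'$ and $p_ip_{i'}'$ have the same $\nu$-mean.
So the differences $p_i-p_i'$ are orthogonal in $L^2(\nu)$, with norms at most one.
Let $\Pi$ be the projection onto the functions of $T_{J_0}$, where $J_0\subset J$ is finite.
By Bessel's inequality $\sum_i\E\|\Pi(p_i-p_i')\|^2\leq|\Omega|^{|J_0|}$.
The terms are all equal, so they vanish.
Let $J_0\uparrow J$.
\end{proof}

From now on we are in regime (II) or (III), so $d=(2+o_q(1))q\ell$.
We write $X\lesssim Y$ for $X\leq q^{o_q(1)}Y$.
Apply Lemma~\ref{Lem_exch} to $T_i=(X_i,K_i,\sigma_i)$.
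Let $\cF$ be the $\sigma$-algebra generated by $\mu$ and $(T_i)_{i>D}$.
Given $\cF$, the variables $T_1,\dots,T_D$ are independent with laws $\pi_1,\dots,\pi_D$.
The sequence $(\pi_i)$ is exchangeable, and hence i.i.d.\ given its empirical distribution.
We write $\bE$ for the expectation given this empirical distribution, which is $\cF$-measurable.

For $y\in\mathbb R^q$ let $y^\perp$ be the projection orthogonal to the constant vectors.
Put
\[
\eta_i=(\pi_i(X_i=c))_{c\in[q]},\qquad\delta_i=\eta_i^\perp,\qquad\chi_i=(\one\{X_i=c\})_{c\in[q]}^\perp.
\]
By the law of large numbers $\bE\eta_1=m$ and $\bE|K_1|=\kappa$.
Our potential is
\[
V=W+q^{1/4}\|M\|^2+q^{1/2}\kappa,\qquad\text{where}\quad W=\bE\|\delta_1\|^2,\quad M=m^\perp.
\]
Note that $\|M\|^2\leq W$.
Moreover, $V$ is the average over all sites of
\[
v_i=\|\delta_i\|^2+q^{1/4}M\cdot\chi_i+q^{1/2}|K_i|.
\]
By Lemma~\ref{Lem_exch}(b) these quantities do not involve $\sigma$, so \eqref{eqcavity} applies to them.

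Almost surely
\begin{equation}\label{eqself}
\bE[\pi_1(\sigma_1=c)^2]=o_q(1/q)\quad\text{for all }c,\qquad\sum_c\bE[\pi_1(\sigma_1=c)^2]\leq q^{-1/3}.
\end{equation}
Indeed, for finite $J_0$ the average over $i$ of $\mu(\sigma_i=c\mid T_{J_0})^2$ is the mean overlap of two independent samples conditioned on the same value of $T_{J_0}$.
So it obeys the bounds of Lemma~\ref{Lem_apriori}.
Now let $J_0$ increase to an infinite set with infinite complement.
The conditional probabilities converge in $L^2$, at the same rate for all $i$ in the complement.

\subsection{Two estimates}
The first estimate controls the normalising factor in \eqref{eqcavity}.

\begin{lemma}\label{Lem_denom}
For $D\leq d$ there is an event $\cB$, determined by $\pi_1,\dots,\pi_D$, with $\bE\one_\cB\leq\eul^{-\sqrt q}V^{50}$ and the following property.
If $\cB$ fails and $|B|\leq\sqrt q$, then $\mu(T_{D,B}S\neq\emptyset\mid\cF)\gtrsim1/q$.
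\end{lemma}
\begin{proof}
Let $\hat\eta_j(c)$ be the $\pi_j$-probability that $\sigma_j=c$ and that $j$ is frozen or fragile.
Put $s_j=\sum_c(\hat\eta_j(c)-1/q)_+^2\in[0,1]$.
Then $s_j\leq2\|\delta_j\|^2+2\pi_j(K_j\neq\emptyset)$.
Together with \eqref{eqself} this gives $\bE s_1\leq\min\{2V,q^{-1/3}\}$.
Let $k=q^{0.9}$ and $\cB=\{\sum_{j\leq D}s_j\geq k\}$.
The Chernoff bound gives
\[
\bE\one_\cB\leq(\eul d\,\bE s_1/k)^k\leq q^{0.11k-(k-50)/3}(2V)^{50}\leq\eul^{-\sqrt q}V^{50}.
\]
If $\cB$ fails, there is a set $Q$ of at least $q-17k$ colours $c\notin B$ with $\sum_j(\hat\eta_j(c)-1/q)_+^2\leq1/16$.
For these colours $\prod_j(1-\hat\eta_j(c))\geq\exp(-1-\sum_j\hat\eta_j(c))$.
Since $\sum_{c,j}\hat\eta_j(c)\leq d$, Jensen's inequality shows that these products sum to at least $|Q|\exp(-1-d/|Q|)\gtrsim1/q$.
Now apply \eqref{eqmissing} and Lemma~\ref{Lem_fragile}(c).
\end{proof}

As $V\leq q^2$, the lemma and \eqref{eqw} give $w_D,\hat w_D\lesssim q^x$.
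Consequently,
\begin{equation}\label{eqweight}
w_D\cZ_D^{x-1},\ \hat w_D\cZ_D^{x-1}\lesssim q\qquad\text{if }\mu(\cB)\leq1/2\text{ and }|B|\leq\sqrt q.
\end{equation}
For $D<d-1$ the bound on $w_D$ carries an additional factor $d\theta$.

The second estimate concerns the vector $Y=(\mu(A=\{c\}\mid\cF))_{c\in[q]}^\perp$.

\begin{lemma}\label{Lem_linear}
For $D=d-1$ we can write $Y=Y_0+Y_1$ with
\[
M\cdot Y_0\leq0,\qquad\|Y_0\|\lesssim q^{-1}\|M\|,\qquad\bE\|Y_1\|^2\lesssim q^{-3}W.
\]
For smaller $D$ the same holds with an additional factor $C$.
\end{lemma}
\begin{proof}
We treat $D=d-1$; for smaller $D$ only the powers of $q$ change.
Let $\|\cdot\|_2$ be the norm of $L^2(\bE)$.
By Lemma~\ref{Lem_apriori} and \eqref{eqself}, for $c\neq c'$,
\[
\|1-\eta_1(c)\|_2\leq\eul^{-(1-o_q(1))/q},\qquad\|1-\eta_1(c)-\eta_1(c')\|_2\leq\eul^{-(2-o_q(1))/q}.
\]
The first bound also holds for $1-t_1$, where $t_j=\sum_c\eta_j(c)/q\leq1/q$.
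So a product of at least $D-2$ independent factors of the first kind has norm $\lesssim q^{-2}$.
For factors of the second kind the norm is $\lesssim q^{-4}$.

We have $Y=(y-r)^\perp$, where $y_c=\prod_{j\leq D}(1-\eta_j(c))$ and $r_c=\mu(c\in A,\,|A|\geq2\mid\cF)$.
Put $Y_0=(\bE y)^\perp$.
The function $\bE y_c=(1-m_c)^D$ of $m_c$ is decreasing, with Lipschitz constant $\lesssim1/q$ on the relevant range.
This gives both claims about $Y_0$.

Let $y_*=\prod_j(1-t_j)$, and let a superscript $j$ indicate that factor $j$ is omitted.
Replacing $\pi_j$ by an independent copy $\tilde\pi_j$ changes $y_c-y_*$ by
\[
(\delta_j(c)-\tilde\delta_j(c))\,y_c^j+(t_j-\tilde t_j)(y_c^j-y_*^j).
\]
Telescoping gives $\|y_c^j-y_*^j\|_2\lesssim q^{-1}\|\delta_1(c)\|_2$.
So the change has norm $\lesssim q^{-2}\|\delta_1(c)\|_2$.
By the Efron--Stein inequality,
\[
\bE\|(y-\bE y)^\perp\|^2\leq\sum_c\|y_c-y_*-\bE[y_c-y_*]\|_2^2\lesssim q^{-3}W.
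\]

Finally, swapping the coordinates $c,c'$ in all $\eta_j$ turns $r_c$ into $r_{c'}$.
Do so one site at a time.
Step $j$ changes $r_c$ by at most $|\delta_j(c)-\delta_j(c')|$ times the probability that the other sites miss $c$ and one further colour.
This probability has norm $\lesssim q^{-3}$.
So $\|r_c-r_{c'}\|_2\lesssim q^{-2}\|\delta_1(c)-\delta_1(c')\|_2$.
Squaring and summing over $c,c'$ gives $\bE\|r^\perp\|^2\lesssim q^{-4}W$.
\end{proof}

\subsection{The potential is small}
\begin{lemma}\label{Lem_V}
We have $\E[V^{50}]\leq C\eps^{50}$.
\end{lemma}
\begin{proof}
By exchangeability and \eqref{eqcavity},
\begin{equation}\label{eqV}
\E[V^{50}]=\E[V^{49}v_1]=\sum_Dw_D\E\big[\cZ_D^x\,\mu_D(V'^{49}v_0')\big].
\end{equation}

We first compare $V'$ with $V$.
For $i>D$ adjoin $(X_i',K_i')$ to $T_i$, along with the information whether $S$ is clean and whether $S'$ is empty.
If $B\neq\emptyset$, draw independently with odds $\gamma:1$ whether the new vertex is exempt, and record this too.
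By Lemma~\ref{Lem_exch}, both $\delta_i$ and, on $\{S'\neq\emptyset\}$, $\delta_i'$ are conditional expectations given the other enlarged variables.
Lemma~\ref{Lem_fragile} now shows that the average of $\|\delta_i'-\delta_i\|^2$ is at most $\kappa$, that $\|M'-M\|^2\leq\kappa$ and that $\kappa'\leq\kappa$.
So $V'\leq3V$ always.
In the same way, $V'=V$ and $M'=M$ if $B=\emptyset$ and $S$ is clean.

Call an outcome {\em exceptional} if $\cB$ occurs, $\mu(\cB)>1/2$ or $|B|>\sqrt q$.
We have $|V'^{49}v_0'|\leq q^{100}$, $\cZ_D^x\leq2$ and $\pr[|B|>\sqrt q]\leq C\eps^{50}$.
By Lemma~\ref{Lem_denom}, Markov's inequality and \eqref{eqweight}, the exceptional outcomes contribute at most $\frac14\E[V^{50}]+C\eps^{50}$ to \eqref{eqV}.
The other outcomes with $B\neq\emptyset$ contribute at most $C\eps\E[V^{49}]$.

Now let $B=\emptyset$.
Put
\[
z=\mu(A\neq\emptyset\mid\cF),\qquad e=\mu(\text{dirty}\mid\cF)\leq z,\qquad
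Y^{\rm c}=\mu(\chi_0'\one\{\text{clean},\,A\neq\emptyset\}\mid\cF).
\]
Then $\|Y^{\rm c}-Y\|\leq e$ and $\|Y^{\rm c}\|\leq z-e$.
Let $\mathcal G$ be the $\sigma$-algebra that reveals whether $S$ is clean, agrees with $\cF$ on the clean event, and reveals everything on the dirty event.
On $\{S'\neq\emptyset\}$ it determines $(X_i',K_i')_{i>D}$, and these determine $V'$.
So by Jensen's inequality \eqref{eqV} can only increase if we replace $\delta_0'$ by the conditional mean of $\chi_0'$ given $\mathcal G$ and $S'\neq\emptyset$.
We do this before splitting off the exceptional outcomes, whose bound is unaffected.
On the clean event the new vector is $Y^{\rm c}/(z-e)$.
Distinguishing whether $e\geq z/2$, we find
\[
\|Y^{\rm c}\|^2/(z-e)\leq4\|Y\|^2/z+2e.
\]
Moreover, $M\cdot Y^{\rm c}\leq\|M\|\|Y_1\|+e$, and $z\gtrsim1/q$ outside $\cB$.

Let $D=d-1$.
By \eqref{eqweight}, the non-exceptional outcomes with $B=\emptyset$ contribute
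\[
\lesssim q\,\E\Big[V^{49}\,\bE\big[q\|Y\|^2+q^{1/4}\|M\|\|Y_1\|+q^{1/4}e+q^{1/2}|K_0'|\one\{S'\neq\emptyset\}\big]\Big].
\]
By \eqref{eqdirty}, $\bE e\lesssim\kappa/q$ and $\bE[|K_0'|\one\{S'\neq\emptyset\}]\lesssim\kappa/q^2$.
With Lemma~\ref{Lem_linear}, the contribution is therefore
\[
\lesssim\E\big[V^{49}\big(\|M\|^2+q^{-1}W+q^{-1/4}W+q^{1/4}\kappa+q^{-1/2}\kappa\big)\big]\lesssim q^{-1/4}\E[V^{50}].
\]
The same computation bounds the contribution of all $D<d-1$ by $C\theta\E[V^{50}]$.
Altogether,
\[
\E[V^{50}]\leq\tfrac12\E[V^{50}]+C\eps\E[V^{49}]+C\eps^{50}.
\]
The claim follows from Young's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_cavity}}
For (ii) we use the last identity in \eqref{eqab}.
If $\mu(\cB)\leq1/2$ and $|B|\leq\sqrt q$, then $\hat w_D\cZ_D^{x-1}\cZ_D^{\rm ex}\leq C\gamma$ by \eqref{eqweight}.
Otherwise this quantity is at most $C$.
By Lemmas~\ref{Lem_denom} and~\ref{Lem_V} the second case has probability at most $C\eps^{50}$.
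So $\lim\E\langle|I|/n\rangle\leq C\eps^{50}$, and (ii) follows by choosing suitable values of $(n,m)$.

For (i) let $\eps=0$.
In regimes (II) and (III), Lemma~\ref{Lem_V} gives $V=0$.
So no site is fragile, and given $\cF$ the $X_j$ are independent and symmetric, with parameters $\alpha_j$ of mean $\bE\alpha_1=o_q(1)$.
In particular $\cZ_D\geq z_d(0)\gtrsim1/q$, so the bound \eqref{eqweight} always holds.
By Lemma~\ref{Lem_fragile}(b) the new site has parameter $\mu(|A|\geq2\mid\cF)/z$.
Hence \eqref{eqcavity} yields
\[
\E|\alpha_1-\alpha^*|\lesssim q\,\E|\Psi(\alpha_1,\dots,\alpha_{d-1})|+C\theta,\qquad
\Psi=\mu(|A|\geq2\mid\cF)-\alpha^*z.
\]
The function $\Psi$ is affine in each variable and vanishes at $(\alpha^*,\dots,\alpha^*)$.
Its $j$th partial derivative is
$(2\pr[|A^j|=2]-\alpha^*\pr[|A^j|=1])/q$,
where $A^j$ is the set of colours missed by the other sites.
Replace the $\alpha_j$ by $\alpha^*$ one at a time.
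At each step the derivative has absolute mean $\lesssim q^{-3}$ and is independent of $\alpha_j$ under $\bE$.
Thus $\bE|\Psi|\lesssim q^{-2}\bE|\alpha_1-\alpha^*|$, and so
\begin{equation}\label{eqalpha}
\E|\alpha_1-\alpha^*|\leq C\theta.
\end{equation}

Without fragile sites, $S$ has a member with $\tau_1\neq\tau_2$ unless $X_1=X_2\neq*$.
So \eqref{eqalpha} shows that $\cZ_{\rm e}$ and $\cZ_d$ are within $C\theta$ in $L^1$ of $z_{\rm e}=1-(1-\alpha^*)^2/q$ and $z_d(\alpha^*)$.
All the variables $\cZ_{\rm e},\cZ_D$ lie in $[1/C,1]$, where $y\mapsto y^x$ is $Cx$-Lipschitz.
Hence \eqref{eqab} gives
\[
|\log b-x\log z_{\rm e}|\leq Cx\theta,\qquad|\log a-x\log z_d(\alpha^*)+xd\log z_{\rm e}|\leq Cx\theta.
\]
In regime (I) the same bounds follow directly from Lemma~\ref{Lem_I} and \eqref{eqab}.
Since $t/s=(1-\theta)d/2$, we obtain $|\log a+(t/s)\log b-x\So|\leq Cx\theta$.\qed

\section{Concentration}\label{Sec_conc}

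In this section we prove Proposition~\ref{Prop_boost}.
All expectations are untilted.
Let $\theta=\eps^3$.
Take $\lceil(1+\theta)dn/2\rceil$ disjoint pairs of half-edges.
Give each vertex $i\in[n]$ a {\em block} $A_i$ of $d$ half-edges, drawn without replacement.
Join the owners of paired half-edges, and ignore loops.
Given its number $m$ of edges and loops, this graph is $\G(n,m)$.
Moreover, \whp\ $1-\theta\leq2m/(dn)\leq1-\theta/2$.

At the times of a rate one Poisson process we impose {\em clauses}.
A clause is the disjunction of two independent uniformly random literals.
Let $\tau$ be the first time, capped at $n$, at which no colouring satisfies all clauses and avoids $[14]$ on the special vertices.
We need to show that $\tau>0$ \whp

The literals $(v,[14])$ for special $v$, together with the first literals of the clauses up to time $\eps n$, are stochastically dominated by a selection of density $\eps$.
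So Corollary~\ref{Cor_lit} gives
\begin{equation}\label{eqtail}
\pr[\tau\geq\eps n]\geq\tfrac12\exp(-\eps^{49}n).
\end{equation}

\subsection{Inserting a vertex}
Deleting a vertex will mean deleting its edges and clauses as well.
Here $\|\cdot\|_2$ is the $L^2$ norm.

\begin{lemma}\label{Lem_insert}
Let $U\subset[n]$ with $|U|\geq n-d-1$, let $v\notin U$ and let $S\subset[q]^U$.
Let $\tau_0$ be the time, capped at $n$, at which the clauses inside $U$ eliminate $S$.
Join $v$ to at most $d$ vertices of $U$, independently of the clauses.
Assume that at most two neighbours are prescribed.
Assume that the others are revealed one by one, each being any given vertex with conditional probability at most $2/(\theta n)$.
Let $\tau_1\leq\tau_0$ be the corresponding time for the proper extensions of $S$ to $v$, where $v$ may be special.
Then for all $\lambda>0$,
\[
\|\eul^{\lambda\tau_0/2}-\eul^{\lambda\tau_1/2}\|_2\leq C\theta^{-6}\lambda\|\eul^{\lambda\tau_0/2}\|_2.
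\]
\end{lemma}
\begin{proof}
For $R\subset[q]^U$ let $h(R)<\infty$ be the expected uncapped time in which fresh clauses inside $U$ eliminate $R$.
Call a literal {\em costly} for $R$ if imposing it leaves less than a quarter of $h(R)$.
Let $\beta$ be the fraction of costly literals.
A clause with two costly literals arrives after mean time $\beta^{-2}$.
As $h$ is monotone and subadditive, $h(R)\leq\beta^{-2}+h(R)/2$.
So $\beta\leq\sqrt{2/h(R)}$.

Let $100\leq T\leq n$ and $h(R)\geq\sqrt T$.
We claim that, with probability at least $1-C\theta^{-12}T^{-3}$, some member of $R$ extends to $v$ and satisfies all clauses at $v$ up to time $n$.
First go through these clauses.
If the other literal of a clause is on $U$ and is not costly for the current set, impose it.
Otherwise declare an exception and require $v$ to satisfy its own literal.
If there were fewer than $12$ exceptions, choose a set $Q$ of $14$ colours outside $[14]$ that $v$ may still use.
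Then go through the neighbours $w$ that are not prescribed.
Impose $(w,Q)$ unless it is costly, in which case declare an exception.

The final set is non-empty, because its value of $h$ is positive.
If there were fewer than $12$ exceptions in total, then at most $13$ neighbours can use a colour from $Q$, so $v$ can be coloured.
Given an upper bound $D$ on the number of steps, each step is an exception with conditional probability at most $C\theta^{-1}2^DT^{-1/4}$.
We can take $D$ to be $d$ plus the number of clauses at $v$, which is Poisson with mean at most $2$.
The claim follows.

Let $S_t$ be the part of $S$ that survives the clauses inside $U$ up to time $t$.
Let $\varsigma\leq\tau_0$ be the first time, capped at $n$, with $h(S_t)<\sqrt T$.
The claim, applied to the set just before time $\varsigma$, gives
\[
\E[\eul^{\lambda\tau_0};\tau_1<\varsigma]\leq C\theta^{-12}T^{-3}\E[\eul^{\lambda\tau_0}].
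\]
Given the past at time $\varsigma$, repeated use of Markov's inequality shows that $\tau_0-\varsigma>2j\sqrt T$ has probability at most $2^{-j}$.
So $\E[\eul^{\lambda\tau_0};\tau_0-\varsigma>T]\leq CT^{-3}\E[\eul^{\lambda\varsigma}]$ if $T\leq1/\lambda$.
Consequently,
\[
\E\big[\eul^{\lambda\tau_0}\min\{1,\lambda(\tau_0-\tau_1)\}^2\big]
=\lambda^2\int_0^{1/\lambda}2T\,\E[\eul^{\lambda\tau_0};\tau_0-\tau_1>T]\,\mathrm dT
\leq C\theta^{-12}\lambda^2\E[\eul^{\lambda\tau_0}].\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_boost}}
We use the entropy method~\cite[Chapters~4 and~6]{BLM}.
Let $0<\lambda\leq\theta^7$, $\xi=\eul^{\lambda\tau}$ and $\Ent\xi=\E[\xi\log\xi]-\E\xi\log\E\xi$.
We claim that
\begin{equation}\label{eqEnt}
\Ent\xi\leq C\theta^{-12}\lambda^2n\,\E\xi.
\end{equation}
Let $\xi_0\geq\xi$ be obtained by deleting at most $d+1$ vertices that can be reinserted one by one as in Lemma~\ref{Lem_insert}.
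By that lemma and the triangle inequality,
\begin{equation}\label{eqHell}
\E\xi_0\leq4\E\xi,\qquad\E(\sqrt{\xi_0}-\sqrt\xi)^2\leq C\theta^{-12}\lambda^2\E\xi.
\end{equation}
Moreover, if $0<\psi\leq\psi^*$ for a constant $\psi^*$, then
\begin{equation}\label{eqEnt1}
\Ent\psi\leq\E[\psi\log(\psi/\psi^*)-\psi+\psi^*]\leq4\E(\sqrt{\psi^*}-\sqrt\psi)^2.
\end{equation}

Given the blocks, $\xi$ is a function of $n$ independent variables.
The $v$th of them records whether $v$ is special and the timed clauses whose first literal is at $v$.
Deleting $v$ gives an upper bound on $\xi$ that does not depend on this variable.
By tensorisation, \eqref{eqEnt1} and \eqref{eqHell}, the expected entropy of $\xi$ given the blocks satisfies \eqref{eqEnt}.

By the chain rule, it remains to condition on $A_1,\dots,A_{i-1}$ and to show that $\psi(A_i)=\E[\xi\mid A_i]$ has entropy at most $C\theta^{-12}\lambda^2\E\xi$.
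Let the block $A$ maximise $\psi$.
Obtain $\xi_0$ by deleting $i$ and all later vertices whose block meets $A$.
Given $A_i=A'$, the later blocks that we keep have the same law as the later blocks that miss $A'$ given $A_i=A$.
To see this, exchange $A\setminus A'$ with $A'\setminus A$.
So $\psi(A)\leq\E[\xi_0\mid A_i]$.
By \eqref{eqEnt1} and the joint convexity of $(\sqrt y-\sqrt{y'})^2$,
\[
\Ent\psi\leq4\E(\sqrt{\xi_0}-\sqrt\xi)^2.
\]

Now condition on the positions of the elements of $A$.
Given the blocks that we keep, the other entries of the deleted blocks are drawn one by one from a pool of at least $\theta dn/2$ half-edges.
So \eqref{eqHell} applies unless some block contains three elements of $A$.
That event has probability at most $C\theta^{-3}n^{-2}$, and on it we use $(\sqrt{\xi_0}-\sqrt\xi)^2\leq\lambda^2n^2\xi_0$.
The conditional mean of $\xi_0$ only depends on the number of deleted blocks.
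By \eqref{eqHell}, applied to the insertion of blocks that miss $A$, it varies by a factor of at most $4$.
Hence it is always at most $C\E\xi$.
This proves \eqref{eqEnt}.

Letting $\lambda\to0$ in \eqref{eqEnt} gives $\Var\tau=O(n)$.
Herbst's argument gives $\log\E[\eul^{\lambda\tau}]\leq\lambda\E\tau+C\theta^{-12}\lambda^2n$.
Take $\lambda=\eps^{38}$ and compare with \eqref{eqtail}.
We obtain
\[
\E\tau\geq(\eps-C\eps^2-\eps^{11}-o(1))n\geq\eps n/2.
\]
So $\tau>0$ \whp\ by Chebyshev's inequality.
The proposition follows by monotonicity in $m$.\qed

\section{Asymptotics}\label{Sec_asym}

\begin{proof}[Proof of Proposition~\ref{Prop_asym}]
Let $t=(1-\alpha)/q$ and $s=q(1-t)^d$.
Suppose first that $\alpha\leq1/10$, so that $s\leq q\eul^{-0.9d/q}=o_q(1)$.
By \eqref{eqmissing} we have $0<\Phi(\alpha)\leq s$.
Turning one symbol from a uniformly random colour into $*$ raises $\pr[|A|\geq k]$ by $k/q$ times the probability that the other symbols miss exactly $k$ colours.
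Hence $\Phi'\leq3ds/q\leq1/2$, and $\Phi$ has a unique fixed point $\alpha^*$ in $[0,1/10]$.
From $\alpha^*\leq s$ we get $d\alpha^*/q=o_q(1)$, and then $\alpha^*\leq3g$.
Since $dg=O_q(\ell)$, at $\alpha=\alpha^*$ we have $s=2g(1+O_q(\ell/q))$.

For all $\alpha$ we have $z_d=z_{d-1}\cdot(1-t(1-\Phi))$ and $z_d'=(d/q)z_{d-1}\cdot(1-\Phi)$.
Therefore
\[
\Sigma_{d,q}'(\alpha)=\frac dq\Big(\frac{1-\Phi(\alpha)}{1-t(1-\Phi(\alpha))}-\frac{1-\alpha}{1-t(1-\alpha)}\Big)
\]
has the sign of $\alpha-\Phi(\alpha)$.
So $\alpha^*$ is stationary and minimises $\Sigma_{d,q}(\cdot)$ on $[0,1/10]$.
In particular $\So\leq\Sigma_{d,q}(0)\leq f$.

Since $(1-t)^2=(1-1/q)(1-qt^2)+\alpha^2/q$, we can write
\begin{equation}\label{eqSigma2}
\Sigma_{d,q}(\alpha)=f+\frac d2\log\Big(1+\frac{\alpha^2}{(q-1)(1-qt^2)}\Big)+\log\frac{z_d(\alpha)}s.
\end{equation}
At $\alpha^*$ the middle term is $O_q(\ell/q^2)$.
By the Bonferroni inequalities the last term is $-s/2+O_q(s^2+sd/q^2)=-g+O_q(\ell/q^2)$.
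This proves the formula for $\So$.

By \eqref{eqSigma2} and \eqref{eqmissing}, for all $\alpha$,
\[
\Sigma_{d,q}(\alpha)\geq f+\frac{d\alpha^2}{2q}-\log(1+s),\qquad s\leq2q^{2\alpha-1}.
\]
The lower bound exceeds $f\geq\So$ if $0.1\leq\alpha\leq0.9$, and also if $\alpha\geq0.9$ and $d\geq3q\ell$.
In the remaining case $\alpha\geq0.9$ and $d<3q\ell$, so $(1-t)^d\geq q^{-0.31}$.
The numbers of occurrences of the colours are negatively associated~\cite{DR}.
Hence
\[
1-z_d(\alpha)\leq(1-(1-t)^d)^q\leq(dt)^2(1-q^{-0.31})^{q-2}\leq t^2,
\]
and so $\Sigma_{d,q}(\alpha)\geq0=\Sigma_{d,q}(1)$.
Thus $\Sigma_{d,q}=\min\{0,\So\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AbMo} E.~Abbe, A.~Montanari: On the concentration of the number of solutions of random satisfiability formulas. Random Struct.\ Algorithms {\bf45} (2014) 362--382.

\bibitem{AMolloy} D.~Achlioptas, M.~Molloy: Almost all graphs with $2.522n$ edges are not 3-colorable. Electron.\ J.\ Combin.\ {\bf6} (1999) R29.

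\bibitem{AMoore} D.~Achlioptas, C.~Moore: The chromatic number of random regular graphs. Proc.\ 8th RANDOM (2004) 219--228.

\bibitem{AN} D.~Achlioptas, A.~Naor: The two possible values of the chromatic number of a random graph. Ann.\ of Math.\ {\bf162} (2005) 1335--1351.

\bibitem{ASS} M.~Aizenman, R.~Sims, S.~Starr: Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. Phys.\ Rev.\ B {\bf68} (2003) 214403.

\bibitem{ACG} P.~Ayre, A.~Coja-Oghlan, C.~Greenhill: Lower bounds on the chromatic number of random graphs. Combinatorica {\bf42} (2022) 617--658; arXiv:1812.09691.

\bibitem{BLM} S.~Boucheron, G.~Lugosi, P.~Massart: Concentration Inequalities. Oxford University Press (2013).

\bibitem{Car} G.~Carenini: A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC TR26-229 (2026).

\bibitem{CEH} A.~Coja-Oghlan, C.~Efthymiou, S.~Hetterich: On the chromatic number of random regular graphs. J.\ Combin.\ Theory Ser.\ B {\bf116} (2016) 367--439.

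\bibitem{COP} A.~Coja-Oghlan, W.~Perkins: Spin systems on Bethe lattices. Comm.\ Math.\ Phys.\ {\bf372} (2019) 441--523.

\bibitem{CV} A.~Coja-Oghlan, D.~Vilenchik: The chromatic number of random graphs for most average degrees. Int.\ Math.\ Res.\ Not.\ (2016) 5801--5859.

\bibitem{DSS1} J.~Ding, A.~Sly, N.~Sun: Satisfiability threshold for random regular NAE-SAT. Comm.\ Math.\ Phys.\ {\bf341} (2016) 435--489.

\bibitem{DSS2} J.~Ding, A.~Sly, N.~Sun: Maximum independent sets on random regular graphs. Acta Math.\ {\bf217} (2016) 263--340.

\bibitem{DSS3} J.~Ding, A.~Sly, N.~Sun: Proof of the satisfiability conjecture for large $k$. Ann.\ of Math.\ {\bf196} (2022) 1--388.

\bibitem{DR} D.~Dubhashi, D.~Ranjan: Balls and bins: a study in negative dependence. Random Struct.\ Algorithms {\bf13} (1998) 99--124.

\bibitem{Evans} L.~C.~Evans: Partial Differential Equations, 2nd edition. American Mathematical Society (2010).

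\bibitem{JLR} S.~Janson, T.~\L uczak, A.~Ruci\'nski: Random Graphs. Wiley (2000).

\bibitem{Kallenberg} O.~Kallenberg: Probabilistic Symmetries and Invariance Principles. Springer (2005).

\bibitem{KPGW} G.~Kemkes, X.~P\'erez-Gim\'enez, N.~Wormald: On the chromatic number of random $d$-regular graphs. Adv.\ Math.\ {\bf223} (2010) 300--328.

\bibitem{KPW} F.~Krzakala, A.~Pagnani, M.~Weigt: Threshold values, stability analysis, and high-$q$ asymptotics for the coloring problem on random graphs. Phys.\ Rev.\ E {\bf70} (2004) 046705.

\bibitem{MPWZ} R.~Mulet, A.~Pagnani, M.~Weigt, R.~Zecchina: Coloring random graphs. Phys.\ Rev.\ Lett.\ {\bf89} (2002) 268701.

\bibitem{OAI} OpenAI: A limiting satisfiability threshold for every fixed clause size. Preprint (2026), github.com/openai/math.

\bibitem{Pan13} D.~Panchenko: Spin glass models from the point of view of spin distributions. Ann.\ Probab.\ {\bf41} (2013) 1315--1361.

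\bibitem{PanPotts} D.~Panchenko: The M\'ezard--Parisi formula for diluted Potts models. arXiv:2611.20345 (2026).

\bibitem{PanSAT} D.~Panchenko: The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula. arXiv:2611.35973 (2026).

\bibitem{Rivoire} O.~Rivoire: Properties of atypical graphs from negative complexities. J.\ Stat.\ Phys.\ {\bf117} (2004) 453--476.

\bibitem{Tal} M.~Talagrand: Mean Field Models for Spin Glasses, Volume I. Springer (2011).

\bibitem{Zak} P.~Zakharov: Threshold existence for random NAE-$k$-SAT and random hypergraph $2$-colourability. arXiv:2611.01338 (2026).

\bibitem{ZK} L.~Zdeborov\'a, F.~Krzakala: Phase transitions in the coloring of random graphs. Phys.\ Rev.\ E {\bf76} (2007) 031131.

\end{thebibliography}
\end{document}
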